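\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\osc}{\mathrm{osc}}

\title[The gap in the Delsarte bound]
{An Exponential Gap in the Delsarte Bound for Orthogonal Arrays and Codes over Every Alphabet}
\author{Claude}
\date{Autonomous unpublished manuscript}

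\begin{document}

\begin{abstract}
We show that Delsarte's linear programming bounds for orthogonal arrays and for codes are off by a factor exponential in the length. This holds over every alphabet of size $q\ge2$, at every relative strength or distance strictly between $0$ and $1-1/q$, with no linearity assumption.

The proof starts from the obstacle problem with which Salmon found the rate of the binary program. Perturbing its solution, we show that the distance distribution of an array or code meeting the bound would have to oscillate at certain frequencies on the contact set. An argument from additive combinatorics shows that the distance distribution of an actual set of words cannot oscillate in this way.
\end{abstract}

\maketitle
\begingroup
\small
\tableofcontents
\endgroup

\section{Introduction}

Fix an alphabet $\Sigma$ of size $q\ge2$. An orthogonal array of strength $d-1$ is a finite multiset of words in $\Sigma^n$, called its rows, whose restriction to any $d-1$ coordinates is uniformly distributed. A code of minimum distance $d$ is a set of words any two of which differ in at least $d$ coordinates. Write $N_q(n,d)$ for the least number of distinct rows of such an array, and $A_q(n,d)$ for the largest size of such a code. Delsarte~\cite{Del} bounded both by linear programming:
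\begin{equation}\label{eq:delsarte}
 N_q(n,d)\ge\frac{q^n}{D_q(n,d)},\qquad A_q(n,d)\le D_q(n,d).
\end{equation}
Here $D_q(n,d)$ is the optimum of the program for codes, defined in Section~\ref{sec:programs}, and $q^n/D_q(n,d)$ is exactly the optimum of the program for arrays~\cite{Lev,DL}.

When $d$ is proportional to $n$, progress on both problems has stayed within \eqref{eq:delsarte}. This applies to the bounds of Rao~\cite{Rao} and Levenshtein~\cite{Lev} for arrays, and to those of McEliece, Rodemich, Rumsey, and Welch~\cite{MRRW}, Aaltonen~\cite{Aal}, and Ben-Haim and Litsyn~\cite{BL} for codes. In 2026 the binary exponent was lowered by OpenAI~\cite[Chapter~2]{OpenAI}, by Alrabiah and Guruswami~\cite{AG}, and by Gay, Jeronimo, and Liu~\cite{GJL}; see~\cite{ABCR} for related work on larger alphabets. Salmon~\cite{SalHalf,Sal} then determined the exponent of $D_2$ itself, and in~\cite{SalDes} that of the program for spherical designs.

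This leaves the question of whether the exponents in \eqref{eq:delsarte} are the true ones. Samorodnitsky~\cite{Sam} showed that the binary program stays exponentially above the Gilbert--Varshamov bound, but that bound is not known to be sharp. Stronger relaxations have been proposed~\cite{Sch,CJJ,LL,CJJLL}, and these papers do not obtain a better exponent. We answer the question in the negative, for arrays and for codes, over all alphabets and throughout the range $0<d/n<1-1/q$.

Call a probability measure $\mu$ on $\Sigma^n$ \emph{$(d-1)$-wise uniform} if its marginal on any $d-1$ coordinates is uniform, and put $\|\mu\|^2=\sum_\bx\mu(\bx)^2$.

\begin{theorem}[Main result]\label{thm:main}
Let $q\ge2$ and $0<\delta<1-1/q$. There is $\eps=\eps(q,\delta)>0$ such that, for all large $n$ and $d=\lceil\delta n\rceil$,
\[
 N_q(n,d)\ge e^{\eps n}\frac{q^n}{D_q(n,d)},\qquad
 A_q(n,d)\le e^{-\eps n}D_q(n,d).
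\]
More generally, every $(d-1)$-wise uniform measure has $\|\mu\|^{-2}\ge e^{\eps n}q^n/D_q(n,d)$.
\end{theorem}

\begin{remark}[Earlier bounds]
A positive semidefinite kernel on a subset of $\Sigma^n$ can be extended by zero and averaged over the isometry group. Hence kernel bounds that pass through shortened or constant-weight codes are no stronger than $D_q$; this is Rodemich's principle, see~\cite{DL}. Theorem~\ref{thm:main} improves all of them exponentially. Remark~\ref{rem:channels} treats the bounds from classical-quantum channels.
\end{remark}

\begin{remark}[Bounded independence]
Orthogonal arrays are the sample spaces of bounded independence used in derandomization~\cite{ABI}. Let $\mathcal J(\delta)$ be the elliptic rate function of~\cite[Theorem~1.1]{Sal}. By that theorem and Theorem~\ref{thm:main}, any $\delta n$-wise uniform distribution on $n$ bits has entropy at least $(1-\mathcal J(\delta)+\eps')n$ bits for large $n$, with $\eps'>0$ depending on $\delta$. For instance, a binary array of strength $(\frac12-\frac1\pi)n$ needs $2^{(1/2+\eps')n}$ rows, where the program gives $2^{n/2+o(n)}$.
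\end{remark}

\begin{remark}[The size of the gap]
The proof is by contradiction and gives no useful value of $\eps$. It does not determine the true exponents of $N_q$ or $A_q$.
\end{remark}

\subsection*{Method and attribution}

The starting point is due to Salmon~\cite{Sal}, who builds on~\cite{SalHalf} and~\cite[Chapter~1]{OpenAI}. The normalized log-modulus of the generating function of an auxiliary function is subharmonic and lies below two obstacles, so it lies below the solution of an obstacle problem. Salmon solves this problem for $q=2$ and uses it to limit what the program can prove. We use the same problem, for every $q$, to describe an array or code that meets the bound.

Section~\ref{sec:obstacle} finds the properties of the solution that we need, without a closed form. Section~\ref{sec:flat} shows that an array or code meeting the bound has, over a range of distances, at most subexponentially more pairs than a random set. Section~\ref{sec:cancel} deduces that its distance distribution has exponentially small Fourier sums near frequencies with a large prime denominator. This is the step that uses information unavailable to the program. Section~\ref{sec:raise} raises the obstacle at one such frequency and obtains a contradiction.

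Other borrowed tools are a theorem of Bergweiler and Eremenko~\cite{BE} on polynomials with positive coefficients, H\"ormander's $\bar\partial$-estimate, and the classical method of polarization. The localization in Section~\ref{sec:cancel} is that of Elias and Bassalygo~\cite{Bas}, mixed with erasures in the spirit of Laihonen and Litsyn~\cite{LaL}. The iteration in Lemma~\ref{lem:multiply} comes from the work of Ben-Sasson, Lovett, and Ron-Zewi on approximate duality~\cite{BR,BLR}.

\subsection*{Use of Generative Artificial Intelligence}

An AI model found the proofs and wrote this paper. No step relies on machine computation.

\section{The program and its generating functions}\label{sec:programs}

Put $\theta=1-1/q$ and $\nu_k=q^{-n}\binom nk(q-1)^k$. Rates are in nats, and for $0<R<\ln q$ we write $R^*=\ln q-R$. Limits are taken along an infinite set of lengths $n$. We write $X\lesssim Y$ for $X\le e^{o(n)}Y$, uniformly in indices and points, when all other parameters are fixed.

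Let $p_j$ be the Krawtchouk polynomial of degree $j$, normalized by $p_j(0)=1$. The kernel $p_j(d_H(\bx,\bx'))$, where $d_H$ is Hamming distance, is positive semidefinite, and $|p_j|\le1$. For $g=\sum_ja_jp_j$, the trace norm of the kernel $g(d_H)$ on $L^2$ of the uniform probability measure is $\sum_j|a_j|$.

\begin{definition}[Delsarte program]
The value $D_q(n,d)$ is the minimum of $g(0)$ over $g=\sum_ja_jp_j$ with $a_0=1$, all $a_j\ge0$, and $g(k)\le0$ for $d\le k\le n$.
\end{definition}

We use two complex coordinates $z$ and $y$, related by an involution, and a function $\ell$:
\[
 y=\frac{1-z}{1+(q-1)z},\qquad
 \ell(z)=\ln\Bigl|\frac{1+(q-1)z}q\Bigr|,\qquad \ell(z)+\ell(y)=-\ln q.
\]
To $g$ we attach the polynomials $L(z)=\sum_kL_kz^k$, where $L_k=\nu_kg(k)$, and $a(y)=\sum_ja_jy^j$. The MacWilliams identity is
\begin{equation}\label{eq:macwilliams}
 L(z)=\Bigl(\frac{1+(q-1)z}q\Bigr)^na(y).
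\end{equation}
We call $a$ the $y$-form of $L$. The $y$-form of $a$ is $q^nL$.

\begin{definition}[Delsarte pair]
A Delsarte pair consists of nonnegative sequences $(\alpha_k)_{k=0}^n$ and $(\beta_j)_{j=0}^n$ such that, whenever \eqref{eq:macwilliams} holds,
\begin{equation}\label{eq:pair}
 \sum_k\alpha_kL_k=\sum_j\beta_ja_j.
\end{equation}
Equivalently, $\beta_j=\sum_k\alpha_k\nu_kp_j(k)$. In particular $\beta_j\le\beta_0$.
\end{definition}

\begin{example}[Measures]
Let $\bx,\bx'$ be independent with law $\mu$, and put
\[
 \alpha^\mu_k=\Pr(d_H(\bx,\bx')=k)/\nu_k,\qquad
 \beta^\mu_j=\E\,p_j(d_H(\bx,\bx')).
\]
This is a Delsarte pair with $\alpha^\mu_0=q^n\|\mu\|^2$ and $\beta^\mu_0=1$. If $\mu$ is $(d-1)$-wise uniform, then $\beta_j^\mu=0$ for $0<j<d$. Resampling each coordinate uniformly with probability $1-\sqrt\rho$ multiplies $\beta^\mu_j$ by $\rho^j$.
\end{example}

\begin{definition}[Potentials]
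A \emph{potential} is a subharmonic function $P$ on $\C$ with $P\le\ln^+|z|+O(1)$. It is \emph{continuous} if $P-\ln^+|z|$ is finite and continuous on the Riemann sphere. Its $y$-form is $P(z)-\ell(z)$, regarded as a function of $y$, and is again a potential. We say that $P$ has \emph{positive type} if $P(\bar z)=P(z)\le P(|z|)$, and then put
\[
 P^\dagger(x)=\inf_{r>0}\bigl(P(r)-x\ln r\bigr)\qquad(0\le x\le1).
\]
\end{definition}

If $P$ has positive type, then $P(r)$ is convex in $\ln r$, with slopes in $[0,1]$. By Cauchy's estimate, $|L|\le e^{nP}$ implies $|L_k|\le e^{nP^\dagger(k/n)}$.

For $0<\rho<1$, the dilation $z\mapsto\rho z$ acts on $y$-forms by $a\mapsto A^na(B/A)$ and $P\mapsto\ln|A|+P(B/A)$, where
\begin{equation}\label{eq:dilation}
 A=\frac{1+(q-1)\rho+(q-1)(1-\rho)y}q,\qquad
 B=\frac{1-\rho+(q-1+\rho)y}q.
\end{equation}
This substitution preserves positivity of coefficients. It also preserves positive type, because $\ln s+P(t/s)$ is nondecreasing in both $s>0$ and $t>0$. The same statements hold with $z$ and $y$ exchanged.

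\begin{lemma}[Polynomials with a given profile]\label{lem:positive}
Let $P$ be a continuous potential of positive type. There are polynomials $L$ of degree $n$ with positive coefficients such that $|L|\lesssim e^{nP}$ on $\C$ and $L_k\gtrsim e^{nP^\dagger(k/n)}$ for $0\le k\le n$.
\end{lemma}

\begin{proof}
By~\cite[Theorem~1]{BE}, a conjugation-symmetric measure of mass at most one whose logarithmic potential satisfies $P(z)\le P(|z|)$ is a weak limit of normalized zero-counting measures of polynomials $Q$ with positive coefficients. Write $N=\deg Q$. After rescaling $Q$, we have $N^{-1}\ln|Q|\to P$ in $L^1_{\mathrm{loc}}$ and uniformly on compact subsets of $(0,\infty)$~\cite[Appendix]{BE}. Hartogs' lemma, with the maximum principle for $Q/z^N$ near infinity, gives $\limsup\sup_\C(N^{-1}\ln|Q|-P)\le0$.

Apply the substitution \eqref{eq:dilation} to these polynomials, with $\rho$ close to $1$. It changes $P$ uniformly little, and $B/A$ maps $[0,\infty]$ to a compact subset of $(0,\infty)$. So for every $\gamma>0$ there is a $Q$ with positive coefficients such that
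\[
 N^{-1}\ln|Q|\le P+\gamma\ \text{ on }\C,\qquad
 N^{-1}\ln Q\ge P-\gamma\ \text{ on }[0,\infty).
\]
Take $L=Q^{\lfloor n/N\rfloor}(1+z)^{n-N\lfloor n/N\rfloor}$. The method of types gives $L_k\ge n^{-O_Q(1)}\inf_rL(r)r^{-k}$: tilt the coefficients to have total mean $k$, round the tilted law to a type, and alter $O_N(1)$ factors to make the exponent exactly $k$. Now let $\gamma$ tend to zero slowly.
\end{proof}

\section{The obstacle problem over an arbitrary alphabet}\label{sec:obstacle}

We refer to~\cite{Ran} for standard potential theory. In the $z$-plane put
\[
 \T=\{|z|=1\},\qquad \Gamma=\{|y|=1\},\qquad
 \Omega=\{|y|<1\},\qquad G=\Omega\cap\{|z|<1\}.
\]
The function $2\Re z+(q-2)|z|^2$ vanishes exactly on $\Gamma$ and is positive exactly on $\Omega$. So $\Gamma$ passes through $0$, lies in $\Re z\le0$, and satisfies $|1-z|^2=1+(q-1)|z|^2$. It crosses $\T$ for $q\le3$, touches it for $q=4$, and lies inside it for $q\ge5$. The map $z\mapsto y$ exchanges $\T$ and $\Gamma$ and preserves $G$.

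\subsection{The envelope}

Following~\cite[Section~3]{Sal}, let $V=V_R$ be the supremum of the subharmonic functions below
\[
 \psi_R(z)=\min\{\ln^+|z|,\ R+\ell(z)+\ln^+|y|\},
\]
and let $U=U_R$ be its $y$-form. By the maximum principle, a potential $P$ lies below $\psi_R$ if and only if
\begin{equation}\label{eq:thin}
 P\le0\ \text{ on }\T,\qquad P\le R+\ell\ \text{ on }\Gamma.
\end{equation}

Put $\Phi(z)=\frac12\ln((1+(q-1)|z|^2)/q)$. The class of functions $P-\Phi$, with $P$ a potential, is invariant under rotations of the sphere with stereographic coordinate $\sqrt{q-1}\,z$. Since $\psi_R-\Phi$ is uniformly continuous on this sphere, so is $V-\Phi$. Thus $V$ is a continuous potential. Poisson modification and \eqref{eq:thin} show that $V$ and $U$ are harmonic away from the \emph{contact sets} $\T\cap\{V=0\}$ and $\Gamma\cap\{V=R+\ell\}$. From the definition,
\begin{equation}\label{eq:symmetry}
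 U_R(y)=R+V_{R^*}(y),\qquad 0\le V_{R'}-V_R\le R'-R\quad(R\le R').
\end{equation}
We have $\Phi=0$ on $\T$ and $\Phi=\ell+\frac12\ln q$ on $\Gamma$, so \eqref{eq:thin} gives
\begin{equation}\label{eq:minorants}
 V\ge\ell,\qquad V\ge-R^*,\qquad V\ge\Phi+\min\{0,R-\tfrac12\ln q\}.
\end{equation}
Hence $V(1)=U(0)=0$, $V(0)=-R^*$, and $U(1)=R$. Moreover all of $\T$ is in contact if $R\ge\frac12\ln q$, and all of $\Gamma$ is in contact if $R\le\frac12\ln q$.

We write the Green function of the unit disk as
\begin{equation}\label{eq:green}
 \mathfrak g(z,\zeta)=\ln\Bigl|\frac{1-\bar\zeta z}{z-\zeta}\Bigr|
 =\frac12\ln\Bigl(1+\frac{(1-|z|^2)(1-|\zeta|^2)}{|z-\zeta|^2}\Bigr).
\end{equation}

\begin{proposition}[Shape of the envelope]\label{prop:shape}
The potential $V$ has positive type and vanishes on an arc of $\T$ around $1$. For every $r_2<1$ there is $c>0$ such that
\begin{equation}\label{eq:strict}
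 V(|z|)-V(z)\ge c|z|(\arg z)^2\qquad(z\in\overline G,\ |z|\le r_2).
\end{equation}
\end{proposition}

\begin{proof}
We first prove the first sentence, together with the strict inequality $V(z)<V(|z|)$ for $z\in\overline G$ with $|z|<1$ and $z\ne|z|$.

\emph{The case $R\ge\frac12\ln q$.} Here $V=0$ on $\T$, so $V=-\int\mathfrak g(\cdot,\zeta)\,d\mathfrak m(\zeta)$ in the disk. The measure $\mathfrak m$ is nonzero, atomless, conjugation-symmetric, and carried by $\Gamma$. If $\Re\zeta\le0$, the mean of $|z-\zeta|^2$ and $|z-\bar\zeta|^2$ is at most $\bigl||z|-\zeta\bigr|^2$. For fixed moduli, \eqref{eq:green} is strictly convex and decreasing in $|z-\zeta|^2$. Therefore
\[
 \mathfrak g(z,\zeta)+\mathfrak g(z,\bar\zeta)\ge2\mathfrak g(|z|,\zeta).
\]
For $\zeta\in\Gamma\setminus\{0\}$ and $z\ne|z|$, equality forces $\Re\zeta=0$ and $z<0$. Then $q=2$ and $z\notin\overline G$. Outside the disk, the same argument applies to $V-\ln|z|$ as a function of $1/z$.

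\emph{The case $R<\frac12\ln q$.} Let $T$ be a reflection in a line through $0$. Let $O$ be an open set, disjoint from $\Gamma$, at each of whose boundary points $Tz=z$ or $Tz\in\Gamma$. When $Tz\in\Gamma$ we have $V(Tz)=\Phi(z)+R-\frac12\ln q\le V(z)$. So replacing $V$ by $\max\{V,V\circ T\}$ on $O$ gives a potential that satisfies \eqref{eq:thin}. By maximality, $V\circ T\le V$ on $O$.

Taking $O=\{z:\Re z>\Re Tz,\ Tz\in\Omega\}$ shows that $V(re^{\ii\eta})$ is nonincreasing in $|\eta|$ as long as $re^{\ii\eta}\in\Omega$. Taking $Tz=-\bar z$ and $O=T(\C\setminus\overline\Omega)$ shows that $V(z)\le V(-\bar z)\le V(|z|)$ outside $\overline\Omega$. So $V$ has positive type. On the upper half of $G$, the harmonic function $\partial_\eta V$ is nonpositive. It is not identically zero, since a bounded radial harmonic function there is constant and $V(0)\ne V(1)$. So it is negative, which gives the strict inequality. By monotonicity, the zero set of $V$ in $\T\cap\Omega$ is an arc centered at $1$. If it were a point, $U$ would be harmonic in the unit disk with boundary value $R$, contradicting $U(0)=0$.

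\emph{The quadratic bound.} By \eqref{eq:symmetry}, an arc of $\Gamma$ around $0$ is in contact, so $V|_G$ continues harmonically across $0$. Its derivative there in the real direction is positive, by Hopf's lemma and $V\ge V(0)$. This gives \eqref{eq:strict} for small $|z|$. For $0<r<1$, expand $V(re^w)=V(r)+\Re(c_1w+c_kw^k+\cdots)$ with real coefficients, where $c_k\ne0$ and $k\ge2$. Positive type gives $c_k\Re(w^k)\le c_k(\Re w)^k$ for all $w$. The choice $w=e^{\ii\pi/k}$ gives $c_k>0$, and then $w=e^{2\pi\ii/k}$ gives $k=2$. So $\partial_\eta^2V<0$ on $(0,1)$, and \eqref{eq:strict} follows by compactness.
\end{proof}

Let $\eta_R\in(0,\pi]$ be maximal such that $e^{\ii\eta}\in\Omega$ and $V(e^{\ii\eta})=0$ for $|\eta|<\eta_R$. By reflection, $V$ continues harmonically across this arc from either side. Let $\omega(\eta)$ and $\omega^+(\eta)$ be the values of $\partial V/\partial\ln|z|$ at $e^{\ii\eta}$ from inside and from outside. They are real analytic. Put
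\[
 \delta_R=\omega(0).
\]

\begin{lemma}\label{lem:slope}
The map $R\mapsto\delta_R$ is a decreasing homeomorphism from $(0,\ln q)$ to $(0,\theta)$. We have $V(r)\ge\theta\ln r$ for $r>0$, and $V^\dagger=0$ on $[\delta_R,\theta]$. There is $\kappa<\theta$ such that, for $0<\rho<1$,
\begin{equation}\label{eq:tilt}
 V(\rho z)-V(z)\ge
 \begin{cases}\delta_R\ln\rho,&0\le z\le1,\\
 \kappa\ln\rho,&-1/(q-1)<z\le1.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Hopf's lemma at $z=1$, applied in $G$ to $-V$, $V-\ell$, and $V_{R'}-V_R$, shows that $0<\delta_R<\theta$ and that $\delta_R$ is strictly decreasing. The contact arcs increase with $R$, so reflection and \eqref{eq:symmetry} give continuity. Similarly $|V|\le R^*$ on the disk gives $\delta_R\to0$ as $R\to\ln q$. For $0<r<1$, convexity gives $\delta_R\ge V(r)/\ln r\ge(R+\ell(r))/\ln r$, so $\delta_R\to\theta$ as $R\to0$.

The second assertion follows from $V(r)\ge\ell(r)\ge\theta\ln r$ and $V(r)\ge\delta_R\ln r$. The first case of \eqref{eq:tilt} is convexity. If $q=2$, then $V$ is even and we take $\kappa=\delta_R$. In general $U(y)-\ln y$ is nonincreasing for $y>0$, which says that $V(-t)-\ln(1+t)$ is nonincreasing for $0\le t<1/(q-1)$. Hence $V(-\rho t)-V(-t)\ge\frac t{1+t}\ln\rho\ge\frac1q\ln\rho$. For $q\ge3$ we take $\kappa=\max\{\delta_R,1/q\}$.
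\end{proof}

\subsection{A lower bound for the program}

The next proposition is the mass concentration argument of~\cite[Section~3]{Sal}, written for general $q$.

\begin{proposition}\label{prop:mass}
If $g=\sum_ja_jp_j$ satisfies $\sum_k\nu_k|g(k)|\le M$ and $\sum_j|a_j|\le Me^{nR}$, then
\begin{equation}\label{eq:kernel}
 \nu_k|g(k)|\le Me^{nV^\dagger(k/n)}.
\end{equation}
For $\delta<\delta_R$ there is $c>0$ such that, for large $n$, every such $g$ has $\sum_{k\le\delta n}\nu_k|g(k)|\le Me^{-cn}$. Moreover $D_q(n,\lceil\delta n\rceil)\ge e^{nR}$ for large $n$.
\end{proposition}

\begin{proof}
The potential $n^{-1}\ln(|L|/M)$ satisfies \eqref{eq:thin}, so it is at most $V$. This gives \eqref{eq:kernel}. For $r<1$ close to $1$ and $x\le\delta$, we have $V^\dagger(x)\le V(r)-\delta\ln r<0$, which gives the second claim. A feasible $g$ with $g(0)\le e^{nR}$ would satisfy the hypotheses with $M=\sum_k\nu_k|g(k)|\ge1$. Its positive part would have mass at least $M/2$ and lie in $k<\delta n$, a contradiction.
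\end{proof}

\begin{remark}[Channel bounds]\label{rem:channels}
Let $(\sigma_v)_{v\in\Sigma}$ be equiprobable quantum states with Holevo information less than $R$, and let $p_{\mathrm e}$ be the error probability of their pretty good measurement. On $n$ copies, let $\varpi$ be the average state, $\Pi$ its typical projection, and $\sigma'_\bx\le\sigma_\bx$ the typical part of the product state. The kernel $\operatorname{tr}(\Pi\varpi^{-1/2}\sigma'_\bx\varpi^{-1/2}\Pi\sigma'_{\bx'})$ is nonnegative and positive semidefinite, with mean at most $1$ and diagonal at most $e^{nR}$. By the gentle measurement lemma it has mass $1-o(1)$ at distance $(p_{\mathrm e}+o(1))n$. After averaging over isometries, Proposition~\ref{prop:mass} gives $p_{\mathrm e}\ge\delta_R$. So the criterion of~\cite{AG} cannot give a rate below $R$ at relative distance $\delta_R$, whereas Section~\ref{sec:raise} does. This remark is not used later.
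\end{remark}

\subsection{Slopes on the contact arc}

Put $H(r)=r\ln(q-1)-r\ln r-(1-r)\ln(1-r)$. Define
\begin{equation}\label{eq:xR}
 x_R=\min\bigl\{(1-\tau)(2r-r^2/\theta)+\tau\theta:\
 (1-\tau)H(r)+\tau\ln q\ge R^*\bigr\},
\end{equation}
where $0\le r\le\theta$ and $0\le\tau\le1$. This is the Elias distance at rate $R$ when a fraction $\tau$ of the coordinates may be erased. Taking $r=0$ shows that $x_R<\theta$. Section~\ref{sec:cancel} works only at relative distances in $(x_R,\theta)$, so we need the slope $\omega$ to enter this interval.

\begin{proposition}\label{prop:location}
There is a nonempty open interval of $\eta\in(0,\eta_R)$ on which $x_R<\omega(\eta)<\theta$ and $\omega(\eta)<\omega^+(\eta)$.
\end{proposition}

\begin{proof}
We have $\omega(0)<\theta\le\omega^+(0)$, and both functions are even and analytic. So it suffices to show that $\sup\omega>x_R$.

\emph{Full contact.} Suppose that $V=0$ on $\T$. Write $V=-\int\mathfrak g\,d\mathfrak m$ in the disk, and let $M$ be the mass of $\mathfrak m$. For nonzero $z,\zeta\in\Gamma$ in the closed disk,
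\[
 |(1-\bar\zeta z)(1-\zeta z)|
 =\bigl|1-|\zeta|^2-|\zeta|^2(1-|z|^2)z/\bar z\bigr|\le1.
\]
By the symmetry of $\mathfrak m$ and \eqref{eq:thin}, such points $z$ therefore satisfy
\begin{equation}\label{eq:on-gamma}
 \int\ln|z-\zeta|\,d\mathfrak m(\zeta)\le V(z)\le\ln|1-z|-R^*.
\end{equation}
Choose $\lambda>0$, define $c>0$ by $(q-1)c^2=\lambda(1+\lambda)$, and assume that
\begin{equation}\label{eq:lambda}
 (q-2)\lambda\le1,\qquad c\le\tfrac12.
\end{equation}
The first condition gives $(q-2)c\le1$ and $\lambda\le c$, and it implies the second when $q\ge4$. For $|t|=1$, the point
\[
 z(t)=\frac{c(t^2-1)}{t+(q-2)c}
\]
has $\Re(1/z)=1-q/2$ and $|z|\le2c$, so \eqref{eq:on-gamma} applies to it. By Jensen's formula, the mean of $\ln|z(t)-\zeta|$ is at least $\ln c$. The mean of $\ln|1-z(t)|$ is $\ln(1+\lambda)$, since the numerator of $z(t)-1$ has roots $(1+\lambda)/c$ and $-\lambda/c$. Thus
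\begin{equation}\label{eq:affine}
 R^*\le\Lambda(M),\qquad\text{where }\Lambda(x)=x\ln(1/c)+\ln(1+\lambda).
\end{equation}
For $r=\lambda/(1+\lambda)$ we have $H(r)=r\ln\frac{q-1}\lambda+\ln(1+\lambda)>\Lambda(2r)$.

Define $r_0\in(0,\theta)$ by $H(r_0)=R^*$. If $\lambda=r_0/(1-r_0)$ satisfies \eqref{eq:lambda}, we obtain $M>2r_0\ge x_R$. This always happens for $q\le3$. Indeed, $\T$ then meets $\Gamma$, which forces $R^*\le\frac12\ln q<H(\frac16)$ and hence $\lambda<\frac15$. In the remaining case $q\ge4$ and $r_0>1/(q-1)$. Take $\lambda=c=1/(q-2)$, so that $r=1/(q-1)$, and choose $\tau$ with $(1-\tau)H(r)+\tau\ln q=R^*$. Since $\Lambda(\theta)\le\ln(q-1)<\ln q$ and $\Lambda$ is affine and increasing, \eqref{eq:affine} gives $M>2(1-\tau)r+\tau\theta\ge x_R$.

Now $\omega(\eta)=\int(1-|\zeta|^2)|e^{\ii\eta}-\zeta|^{-2}\,d\mathfrak m(\zeta)$, and this integral has mean $M$ over the whole circle. If $q\ge4$, then $\eta_R=\pi$ and we are done. If $q=2$, then $\eta_R=\pi/2$ and the integral is invariant under $\eta\mapsto\pi-\eta$. If $q=3$, then $\eta_R=2\pi/3$. With $X=|\zeta|^2$ and $s=\cos\eta$, the pair $\zeta,\bar\zeta$ then contributes
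\[
 \frac{2(1-X)(1+X+Xs)}{4Xs^2+2X(1+X)s+X^2+(1-X)^2},
\]
which is nondecreasing for $s\le-\frac12$. Since the integral is lower semicontinuous, its supremum over the circle equals its supremum over $|\eta|<2\pi/3$. In every case $\sup\omega\ge M>x_R$.

\emph{Partial contact.} Otherwise $R<\frac12\ln q$, so $V<0$ on $\T\cap\Gamma$. By the monotonicity proved above, $\eta_R<\pi$, the endpoint $e^{\ii\eta_R}$ lies in $\Omega$, and $V<0$ on the rest of $\T\cap\Omega$. We show that $\omega$ has a limit $\omega_*\ge\theta$ at $\eta_R$.

Near the endpoint use the coordinate $w=\arg z-\eta_R+\ii\ln|z|$, and split $V$ into its odd and even parts in $\Im w$. The odd part is harmonic by reflection. The even part is subharmonic, vanishes on the negative real axis, and is harmonic off it. So it has an expansion $\sum_{k\ge0}c_k\Re w^{k+1/2}$. The obstacle gives $c_0\le0$, and the submean inequality at $0$ gives $c_0\ge0$. Hence the gradient of $V$ has a limit at the endpoint, with zero tangential part and normal part $\omega_*$.

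In the $y$-disk we have $U=R-\int\mathfrak g\,d\mathfrak m'$, where $\mathfrak m'$ is symmetric and carried by an arc around $0$ of the curve $2\Re y+(q-2)|y|^2=0$. Let $y$ be a point of this curve beyond the arc, with $\Im y>0$. For $\zeta$ on the arc, $1/y$ and $1/\zeta$ have the same real part $1-q/2$, and so
\[
 2\Im(y\bar\zeta)=(q-2)|y||\zeta||y-\zeta|\operatorname{sgn}(\Im\zeta).
\]
Put $W=(1-|y|^2)(1-|\zeta|^2)$. By \eqref{eq:green}, the point $\zeta$ contributes
\[
 \operatorname{sgn}(\Im\zeta)\,\frac{(q-2)|y||\zeta|W}{|y-\zeta|\,(|y-\zeta|^2+W)}
\]
to $\partial U/\partial\arg y$. Of two conjugate points, the upper one is closer to $y$. So this derivative is nonnegative. By the chain rule its limit at the endpoint is $(\omega_*-\theta)\sin\eta_R$. Thus $\omega_*\ge\theta>x_R$.
\end{proof}

\section{From extremal pairs to flat distance distributions}\label{sec:flat}

\begin{definition}[Extremal pair]
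A sequence of Delsarte pairs is \emph{extremal at rate $R$} if
\[
 \alpha_0=e^{nR^*+o(n)},\qquad \beta_0=e^{o(n)},\qquad
 \alpha_k=0\quad(0<k<\delta_Rn).
\]
\end{definition}

\begin{example}[Codes]\label{ex:code}
Suppose that $\mu$ is uniform on a code of size $e^{nR+o(n)}$ and minimum distance at least $\delta_Rn$. Then $(\alpha^\mu,\beta^\mu)$ is extremal at rate $R$.
\end{example}

\begin{example}[Arrays]\label{ex:array}
Suppose that $\mu$ is $(\lceil\delta_Rn\rceil-1)$-wise uniform and $\|\mu\|^2=e^{-nR^*+o(n)}$. Then
\[
 (\alpha,\beta)=(e^{nR^*}\beta^\mu,\ e^{-nR}\alpha^\mu)
\]
is extremal at rate $R$. It satisfies \eqref{eq:pair} because the $y$-form of $a$ is $q^nL$.
\end{example}

Our aim is to show that neither example occurs. We begin with a consequence of Lemma~\ref{lem:positive}. Apply it to $U$ in the variable $y$. The resulting polynomial has $|L|\lesssim e^{nV}$, so \eqref{eq:pair} shows that all Delsarte pairs satisfy
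\begin{equation}\label{eq:transfer}
 \max_j\beta_je^{nU^\dagger(j/n)}\lesssim\max_k\alpha_ke^{nV^\dagger(k/n)}.
\end{equation}

\begin{proposition}[Flatness]\label{prop:flat}
An extremal pair at rate $R$ satisfies $\alpha_k\lesssim e^{-nV_R^\dagger(k/n)}$ and $\beta_j\lesssim e^{-nU_R^\dagger(j/n)}$.
\end{proposition}

\begin{proof}
Fix $R<R'<\ln q$ and $0<\rho<1$. In this proof $V,U$ denote the envelopes at rate $R'$. Let $Y$ and $X$ be the left and right sides of \eqref{eq:transfer} at this rate, and let $Y_0$ be the maximum defining $Y$, restricted to $j\le\theta n$.

First take the potential whose $y$-form is $U(\rho y)$. It has positive type in $z$, by \eqref{eq:dilation}. The positive $z$-axis is the interval $-1/(q-1)<y<1$. By \eqref{eq:symmetry} and \eqref{eq:tilt}, the potential is at least $V+\kappa\ln\rho$ there, for some $\kappa<\theta$. Lemma~\ref{lem:positive} gives a polynomial with
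\[
 L_k\gtrsim\rho^{\kappa n}e^{nV^\dagger(k/n)},\qquad
 |a_j|\lesssim\rho^je^{nU^\dagger(j/n)}.
\]
By \eqref{eq:pair}, $\rho^{\kappa n}X\lesssim Y_0+\rho^{\theta n}Y$. Since $Y\lesssim X$, the last term can be absorbed. As $\rho$ is arbitrary, we get $X\lesssim Y_0$.

Next take the potential $V(\rho z)$, and let $P$ be its $y$-form, which has positive type. On $[0,1]$ we have $P\ge U+\delta_{R'}\ln\rho$. For $y\ge1$, the bound $V\ge V(0)$ gives $P(y)\ge P(1)+\ell(y)\ge P(1)+\theta\ln y$. So $P^\dagger\ge U^\dagger+\delta_{R'}\ln\rho$ on $[0,\theta]$. Apply Lemma~\ref{lem:positive} to $P$. The resulting polynomial has $|L_k|\lesssim\rho^ke^{nV^\dagger(k/n)}$, and \eqref{eq:pair} with the vanishing of $\alpha_k$ gives
\[
 \rho^{\delta_{R'}n}Y_0\lesssim e^{n(R'-R)}+\rho^{\delta_Rn}X.
\]
Since $\delta_{R'}<\delta_R$, the last term can again be absorbed. As $\rho$ is arbitrary, $X,Y\lesssim e^{n(R'-R)}$. Finally use $V_R\le V_{R'}$ and let $R'\downarrow R$.
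\end{proof}

\begin{definition}[Flat measures]
A sequence of probability measures $\mu$ on $\Sigma^n$ is \emph{$R$-flat} if $\alpha^\mu_k\lesssim e^{-nV_R^\dagger(k/n)}$.
\end{definition}

If $\mu$ is $R$-flat and $g$ satisfies the hypotheses of Proposition~\ref{prop:mass}, then
\begin{equation}\label{eq:flat-kernel}
 \sum_{\bx,\bx'}\mu(\bx)\mu(\bx')\,|g(d_H(\bx,\bx'))|\lesssim M,
\end{equation}
uniformly in $g$ and $M$.

\section{Cancellation in flat distance distributions}\label{sec:cancel}

\subsection{Multiplying a frequency}

Fix $m\ge2$ and put $e_m(t)=e^{2\pi\ii t/m}$. For probability measures $\varsigma,\varsigma'$ on $(\mathbb Z/m)^N$, define
\[
 \disc_k(\varsigma,\varsigma')=\sup_{|\varphi|,|\psi|\le1}
 \Bigl|\sum_{x,v}\varsigma(x)\varsigma'(v)\varphi(x)\psi(v)e_m(k\,x\cdot v)\Bigr|.
\]
A set stands for its uniform measure. We use two standard facts~\cite[Chapters~2 and~6]{TV}. The Balog--Szemer\'edi--Gowers theorem gives an absolute constant $C$ with the following property. If $K\ge2$ and $v_1-v_2=v_3-v_4$ has at least $|T|^3/K$ solutions in a finite subset $T$ of an abelian group, then some $T'\subseteq T$ has $|T'|\ge K^{-C}|T|$ and $|T'+T'|\le K^C|T'|$. Pl\"unnecke's inequality then bounds the size of the $l$-fold sumset of $T'$ by $K^{Cl}|T'|$.

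\begin{lemma}\label{lem:multiply}
For every $m$ and $\gamma>0$ there is $\gamma'>0$ such that, for large $N$ and all $\varsigma,\varsigma',k$,
\[
 \disc_1(\varsigma,\varsigma')\ge e^{-\gamma'N}
 \quad\Longrightarrow\quad \disc_k(\varsigma,\varsigma')\ge e^{-\gamma N}.
\]
\end{lemma}

\begin{proof}
It suffices to fix $1\le k\le m$ and show that $\disc_1\gtrsim1$ implies $\disc_k\gtrsim1$ along any sequence, where $\gtrsim$ now refers to $N$. Discard the atoms of $\varsigma'$ smaller than $m^{-2N}$ and split the others into $O(N)$ dyadic classes. One class $T_0$ has $\varsigma'(T_0)\gtrsim1$ and $\disc_1(\varsigma,T_0)\gtrsim1$. It is enough to show that $\disc_k(\varsigma,T_0)\gtrsim1$.

Put $\widehat\varsigma(v)=\sum_x\varsigma(x)e_m(x\cdot v)$. Call $T$ \emph{biased} if $\E_{v,v'\in T}|\widehat\varsigma(v-v')|\gtrsim1$. By Cauchy--Schwarz this mean is at least $\disc_1(\varsigma,T)^2$. So $T_0$ is biased, and so is every nonempty set on which $|\widehat\varsigma|\gtrsim1$.

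Given a biased $T_l$, sort the differences at which $|\widehat\varsigma|$ is at least half its mean by their number of representations. This gives a set $T_{l+1}$ with three properties: $|\widehat\varsigma|\gtrsim1$ on it; a fraction $\gtrsim1$ of the pairs in $T_l^2$ have their difference in it; and its elements have the same number of representations up to a factor $2$. In particular $T_{l+1}$ is biased. By fixing one member of the pair, we also see that if a set contains a fraction $s$ of $T_{l+1}$, then some translate of it contains a fraction $\gtrsim s$ of $T_l$.

Fix an integer $l_0$. Since $|T_l|\le m^N$, some $1\le l\le l_0$ has $|T_{l+1}|\le m^{N/l_0}|T_l|$. By Cauchy--Schwarz, $T_l$ satisfies the hypothesis of the Balog--Szemer\'edi--Gowers theorem with $K=m^{N/l_0}e^{o(N)}$. The resulting set $T'$ is biased, and a translate of it contains a set $B\subseteq T_0$ with $|B|\gtrsim K^{-C}|T_0|$. Put $D=T'+\{kv:v\in B\}$. This lies in a translate of the $(k+1)$-fold sumset of $T'$, so $|D|\le K^{C(k+1)}|T'|$.

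For $v\in B$ we have $D-kv\supseteq T'$. Therefore
\[
 \E_{v,v'\in T_0}\E_{w,w'\in D}|\widehat\varsigma(w-kv-w'+kv')|^2
 \gtrsim\Bigl(\frac{|B||T'|}{|T_0||D|}\Bigr)^2\gtrsim K^{-2C(k+2)}.
\]
With $x,x'$ independent of law $\varsigma$, the left side equals
\[
 \E_{x,x'}\bigl|\E_we_m((x-x')\cdot w)\bigr|^2\bigl|\E_ve_m(k(x-x')\cdot v)\bigr|^2
 \le\E\,e_m(k(x-x')\cdot(v-v')).
\]
Fixing $x'$ and $v'$ shows that this is at most $\disc_k(\varsigma,T_0)$. Let $l_0\to\infty$.
\end{proof}

\subsection{Localization}

\begin{proposition}[Cancellation]\label{prop:cancel}
We have $x_R\ge\delta_R$. Let $J\subset(x_R,\theta)$ be a compact interval. For every sufficiently large prime $m$ there are $c>0$ and weights $w_k\in[0,1]$, depending on $n$, with the following properties for large $n$.
\begin{enumerate}
\item $w_k=0$ unless $x_R<k/n<\theta$, and $w_k\ge1-e^{-cn}$ if $k/n\in J$.
\item Every $R$-flat sequence satisfies
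\[
 \Bigl|\sum_k\alpha^\mu_kw_ke^{\lambda k}\Bigr|\le e^{-cn}
\]
whenever $|\lambda-2\pi\ii p/m|\le c$ for an integer $p$ not divisible by $m$.
\end{enumerate}
Neither $c$ nor the weights depend on the sequence.
\end{proposition}

\begin{proof}
Choose a compact interval $J'\subset(x_R,\theta)$ containing $J$ in its interior. Fix $r$ from a minimizer in \eqref{eq:xR}. For $x\in J'$, increase $\tau$ until $(1-\tau)(2r-r^2/\theta)+\tau\theta=x$. There is $c_0>0$ such that $\tau\ge c_0$ and $(1-\tau)H(r)+\tau\ln q\ge R^*+2c_0$ throughout $J'$. All estimates below are uniform in $x\in J'$.

\emph{The kernel.} Let $S\in(\Sigma\cup\{*\})^n$ have independent coordinates, equal to $*$ with probability $\tau$ and otherwise uniform. Let $\pi_*$ be uniform on $\Sigma$. For $s\in\Sigma$, let $\pi_s$ give mass $1-r$ to $s$ and $r/(q-1)$ to each other letter. Given $S$, draw $X,X'$ independently from $\prod_i\pi_{S_i}$. Each is uniform on $\Sigma^n$, and $d_H(X,X')$ is binomial with mean $xn$.

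Call $\bx$ \emph{typical} for $S$ if $\prod_iq\pi_{S_i}(\bx_i)\le e^{n(R-c_0)}$. Let $f_S(\bx)$ be this product for typical $\bx$, and zero otherwise. By Hoeffding's inequality, $X$ is typical with probability $1-e^{-\Omega(n)}$. Put
\[
 b_x(k)=\Pr(d_H(X,X')=k,\ X\text{ and }X'\text{ typical}).
\]
The kernel $\E f_S(\bx)f_S(\bx')$ depends only on the distance $k$, and equals $b_x(k)/\nu_k$. It is nonnegative and positive semidefinite, with mean at most $1$ and diagonal at most $e^{nR}$. Proposition~\ref{prop:mass} gives $x\ge\delta_R$. Since $J'$ may be taken as large as we like, $x_R\ge\delta_R$.

Put $\mu_S=f_S\mu$, where $\mu$ is $R$-flat. Let $\kappa_s(v,v')>0$ be invariant under simultaneous permutation of the letters $s,v,v'$, and suppose that $|\kappa_s-1|\le t$. If $t$ is small in terms of $c_0$ and $q$, then
\begin{equation}\label{eq:product}
 \E\sum_{\bx,\bx'}\mu_S(\bx)\mu_S(\bx')\prod_i\kappa_{S_i}(\bx_i,\bx'_i)
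 \lesssim\bigl(\E\,\kappa_{S_1}(X_1,X_1')\bigr)^n.
\end{equation}
To see this, let $M\ge(1-t)^n$ be the right side. The kernel $\E[f_S\otimes f_S\prod_i\kappa_{S_i}]$ depends only on distance and has mean at most $M$. Each $\kappa_s$ is a combination of products $\varphi(v)\psi(v')$ with $|\varphi|,|\psi|\le1$ and total weight at most $1+q^2t$. So the kernel has trace norm at most $(1+q^2t)^ne^{n(R-c_0)}\le Me^{nR}$, and \eqref{eq:flat-kernel} applies.

\emph{A small frequency.} Define
\[
 \Delta_S(\lambda)=\sup_{|\varphi|,|\psi|\le1}
 \Bigl|\sum_{\bx,\bx'}\mu_S(\bx)\mu_S(\bx')\varphi(\bx)\psi(\bx')e^{\lambda d_H(\bx,\bx')}\Bigr|.
\]
We claim that there is $c_1>0$ such that, for every small $t>0$,
\begin{equation}\label{eq:low}
 \E\,\Delta_S(\ii t)\lesssim e^{-c_1t^2n}.
\end{equation}
Fix $s$, write $\pi=\pi_s$, and let $\mathbf e_v\in\mathbb R^\Sigma$ be the standard basis. Put $\chi(v,v')=\langle\mathbf e_v-\pi,\mathbf e_{v'}-\pi\rangle$. Up to unimodular functions of $v$ and of $v'$, the one-letter factor of $e^{\ii td_H}$ is $K=e^{-\ii t\chi}$. Taking means under $\pi$, put
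\[
 K_1(v)=\E_{v'}K(v,v'),\qquad K_0=\E K,\qquad
 K_2(v,v')=K(v,v')-\frac{K_1(v)K_1(v')}{K_0}.
\]
Then $K_0$ and $K_1$ are $1+O(t^2)$, while $K_2=-\ii t\chi+O(t^2)$ has mean zero in each variable. So $K(v,v')$ is the bilinear product of the vectors
\[
 \bigl(K_1(v)|K_0|^{-1/2},\ t^{1/2}(\mathbf e_v-\pi)\bigr),\qquad
 \bigl(K_1(v')|K_0|^{1/2}/K_0,\ t^{-1/2}K_2(\cdot,v')\bigr).
\]
The Hermitian Gram matrix of either family has entries $1+O(t)$, imaginary parts $O(t^2)$, and mean $|K_0|$. Its entrywise modulus therefore has mean at most $|K_0|+O(t^4)$. Always $|K_0|\le1$, and for $s=*$ we have $|K_0|=1-\frac12t^2\E\chi^2+O(t^3)$ with $\E\chi^2>0$. Take tensor products over the coordinates, apply Cauchy--Schwarz, and use \eqref{eq:product} for the moduli of the two Gram matrices. Since $\tau\ge c_0$, this proves \eqref{eq:low}.

\emph{Other frequencies.} Take the prime $m$ large enough for \eqref{eq:low} to hold at $t=2\pi/m$, and put $\gamma=c_1t^2/2$. Let $Z_S=\mu_S(\Sigma^n)^2$, so that $\E Z_S\lesssim1$ by \eqref{eq:product}. Encode words in $(\mathbb Z/m)^{qn}$ by the vectors $\mathbf e_v$. Then $d_H$ is $n$ minus the dot product. Apply Lemma~\ref{lem:multiply} to the normalized $\mu_S$ and its dilate by $p$, with $k$ inverse to $p$ modulo $m$. It shows that either $\Delta_S(2\pi\ii p/m)\le e^{-\gamma'n}Z_S$ or $Z_S\le e^{\gamma n}\Delta_S(2\pi\ii/m)$, for some $\gamma'>0$ depending only on $m,q,\gamma$. Hence
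\[
 \E\,\Delta_S(2\pi\ii p/m)\lesssim e^{-\gamma'n}+e^{-\gamma n}.
\]
The decomposition into products used for \eqref{eq:product} also gives $\Delta_S(\lambda+\lambda')\le e^{O(|\lambda'|n)}\Delta_S(\lambda)$ for small complex $\lambda'$. So
\[
 \Bigl|\sum_k\alpha_k^\mu b_x(k)e^{\lambda k}\Bigr|\le\E\,\Delta_S(\lambda)
\]
is exponentially small on a fixed neighborhood of $2\pi\ii p/m$.

\emph{The weights.} Apply \eqref{eq:product} with $\kappa_s(v,v')=e^{\pm t(\mathbf 1_{v\ne v'}-x)}$, whose mean is at most $e^{t^2}$. For small $t$ it shows that the sum of $\alpha_k^\mu b_x(k)$ over $k/n\notin(x_R,\theta)$ is exponentially small. Put
\[
 w_k=(n+1)\int_{J'}b_x(k)\,dx\qquad(x_R<k/n<\theta),
\]
and $w_k=0$ otherwise. This gives (2) for small $c$. Since $(n+1)\int_0^1\binom nkx^k(1-x)^{n-k}\,dx=1$, we have $w_k\le1$, and Hoeffding's inequality gives (1).
\end{proof}

\section{Raising the obstacle}\label{sec:raise}

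\begin{theorem}\label{thm:none}
For $0<R<\ln q$, there is no sequence of measures as in Example~\ref{ex:code} or Example~\ref{ex:array}.
\end{theorem}

Suppose that there is one. Let $(\alpha,\beta)$ be its extremal pair, and put $\delta=\delta_R$. The distance distribution of $\mu$ is paired with coefficients in $z$ for a code, and with coefficients in $y$ for an array. To treat both at once, put
\[
\begin{array}{c|ccc}
 &u&P&R_u\\ \hline
 \text{code}&z&V&R\\
 \text{array}&y&U&R^*
\end{array}
\]
In both cases $P(u)=P(1)+V_{R_u}(u)$.

\subsection{The perturbed potential}

Apply Propositions~\ref{prop:location} and~\ref{prop:cancel} at rate $R_u$. Choose compact intervals $J_0\subset\operatorname{int}J$ and $J\subset(x_{R_u},\theta)$ such that $\omega\in\operatorname{int}J_0$ and $\omega<\omega^+$ on an open interval of frequencies. That interval contains some $\eta_0=2\pi p/m$, with $m$ a sufficiently large prime and $0<p<m/2$. Fix $\eta_0$ and the resulting $c$ and $w_k$. Let $\xi$ be the distance from $J_0$ to the complement of $J$.

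Choose a small closed interval $I$ centered at $\eta_0$, of length less than $c$, and a small $\sigma>0$. Put
\[
 \Pi=\{u:\ \bigl|\ln|u|\bigr|\le\sigma,\ \arg u\in I\cup(-I)\}.
\]
We take these two rectangles small enough that the following hold. The part of $\Pi$ with $|u|<1$ lies in $G$, and the other coordinate has modulus less than $1$ on all of $\Pi$. The harmonic continuation $\widetilde P$ of $P|_G$ to $\Pi$ satisfies
\begin{equation}\label{eq:kink}
 \frac{\partial\widetilde P}{\partial\ln|u|}\in\operatorname{int}J_0,\qquad
 P-\widetilde P\ge c'\ln|u|\quad\text{for }|u|\ge1,
\end{equation}
with $c'>0$. In the code case we also require $U(y)<U(|y|)$ on $\Pi$, as we may by \eqref{eq:strict} and \eqref{eq:symmetry}.

Let $G_0$ be $G$ with its negative real points removed. It is simply connected. Let $h$ be harmonic in $G_0$ with the following boundary values. At $u=e^{\pm\ii\eta}$, for $\eta\in I=[\eta_1,\eta_2]$, the value is a positive multiple of $(\eta-\eta_1)^3(\eta_2-\eta)^3$ with maximum $1$. Elsewhere it is zero. By Hopf's lemma, the inward derivative $h_1$ of $h$ at $z=1$, taken in the coordinate $z$, is positive. Fix $t>0$ with
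\begin{equation}\label{eq:hopf}
 t(\theta-\delta)<h_1,\qquad\text{and put }b=\tfrac12tU(\tfrac12)>0.
\end{equation}

Next fix $\frac12<r_1<r_2<1$ with $|\ln r_1|\le\xi\sigma/2$. Take $r_1$ so close to $1$ that $h\le b$ at all points of $G_0$ with $|y|\ge r_1$ outside the interior of $\Pi$. In the code case also require $\Pi\subset\{|y|<r_1\}$. Put $x_1=r_1U'(r_1)$, so that $x_1<\delta_{R^*}$. For small $\eps>0$, put
\[
 U_\eps=\max\{(1-\eps t)U,\ U-1\},\qquad O=G_0\cup\operatorname{int}\Pi.
\]
Then $U_\eps\le U$ is a continuous potential of positive type. It equals $(1-\eps t)U$ on $\overline O$, and $U_\eps(r)\le U(r)-2\eps b$ for $r\ge\frac12$.

\begin{lemma}\label{lem:perturbed}
For small $\eps$ there is a holomorphic function $F(y)$ on $O$, real on $(0,1)$, with $\Re F=U_\eps+\eps h$ on $G_0$. Its real part is continuous on $\overline O$, and it has the following properties.
\begin{enumerate}
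\item $\Re F\le U_\eps$ on $\partial O$.
\item There is $c_2>0$ with $\Re F(y)\le F(|y|)-c_2|y|(\arg y)^2$ for $y\in O$, $|y|\le r_2$. Also $r_2F'(r_2)>x_1$.
\item Put $F_y=F$ and $F_z=F+\log((1+(q-1)z)/q)$. Then $\partial\Re F_u/\partial\ln|u|\in J_0$ on $\Pi$, and $\Re F_u\le P(1)+\eps$ on $\Pi\cap\{|u|=1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary values of $h$ are $C^2$ near $\Pi$ and polynomial in $\eta$ on $I$. By reflection, $h$ continues harmonically to the interior of $\Pi$ and is $C^1$ on $\Pi$. This defines $F$ on $O$. On $\partial O\cap\partial G_0$ there is equality in (1). On the three outer sides of each rectangle we have $h\le C\ln|u|$, because $h$ vanishes at the ends of the arcs. So (1) follows there from \eqref{eq:kink}, which also gives (3).

For (2), apply \eqref{eq:strict} to $U$. The function $h$ is bounded, conjugation-symmetric, and continues harmonically to a neighborhood of the segment $0\le y\le r_2$. So $|h(y)-h(|y|)|\le C|y|(\arg y)^2$ on $G_0\cap\{|y|\le r_2\}$. This proves the inequality on $G_0$. The rest of $O$ matters only in the code case. There $\Re F\le U_\eps+C\eps$, while $U(|y|)-U(y)$ has a positive minimum on $\Pi$. Finally $rU'(r)$ is strictly increasing, so $r_2F'(r_2)>x_1$ for small $\eps$.
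\end{proof}

Fix such an $\eps$, small enough that also $(1+b)\eps<\min\{c,\xi\sigma/2\}$ and $\eps b<R$.

\subsection{The test polynomial}

\begin{lemma}\label{lem:dbar}
There are real polynomials $a$ of degree at most $n$ such that, on $\C$,
\begin{equation}\label{eq:approx}
 |a-\mathbf 1_Oe^{nF}|\lesssim e^{nU_\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\gamma>0$. By Lemma~\ref{lem:perturbed}(1), the set $\{\Re F\ge U_\eps+\gamma\}$ is compact in $O$. Choose $\chi\in C_c^\infty(O)$ with values in $[0,1]$ and equal to $1$ on this set. Then $f=e^{nF}\bar\partial\chi$ has $|f|\le Ce^{n(U_\eps+\gamma)}$. Since $U_\eps$ is subharmonic, H\"ormander's theorem~\cite[Theorem~4.4.2]{Hor} gives a solution of $\bar\partial E=f$ with
\[
 \int_\C|E|^2e^{-2nU_\eps}(1+|y|^2)^{-2}\le\int_\C|f|^2e^{-2nU_\eps}\le C'e^{2\gamma n}.
\]
The function $a=\chi e^{nF}-E$ is entire, and this estimate makes it a polynomial of degree at most $n$. The Cauchy--Pompeiu formula on small disks gives $|E|\le C''e^{n(U_\eps+2\gamma)}$ on any fixed compact set. Outside a large disk, the maximum principle for $a/y^n$ gives the same bound with $3\gamma$. Take real parts of the coefficients, and let $\gamma$ tend to zero slowly.
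\end{proof}

Let $L$ correspond to $a$ under \eqref{eq:macwilliams}. For $|\ln r|\le\sigma$, define
\[
 K_k(r)=\frac1{2\pi}\int_{I\cup(-I)}e^{nF_u(re^{\ii\eta})}(re^{\ii\eta})^{-k}\,d\eta.
\]
In the code case put $L_k^{\osc}=w_kK_k(1)$ and $a_j^{\osc}=0$. In the array case put $a_j^{\osc}=w_jK_j(1)$ and $L_k^{\osc}=0$. The weights vanish outside $\delta_{R_u}<k/n<\theta$.

\begin{lemma}[Coefficients]\label{lem:coefficients}
\leavevmode
\begin{enumerate}
\item $|L_0|\lesssim e^{-n(R^*+\eps b)}$, and $|L_k-L_k^{\osc}|\lesssim e^{nV^\dagger(k/n)}$ for $k\ge\delta n$.
\item $|a_j-a_j^{\osc}|\lesssim e^{n(U^\dagger(j/n)-\eps b)}$ for $j\ge x_1n$.
\item Fix $x_0>0$. For large $n$ and $x_0n\le j\le x_1n$, we have $a_j>0$ and $a_j\gtrsim e^{nF(r)}r^{-j}$, where $r\in(0,r_2)$ solves $rF'(r)=j/n$.
\item For every $\gamma>0$ there is $x_0>0$ such that $|a_j|\lesssim e^{\gamma n}$ for $j\le x_0n$.
\end{enumerate}
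\end{lemma}

\begin{proof}
The bound on $L_0=q^{-n}a(1)$ follows from \eqref{eq:approx}, since $y=1$ is not in $O$. For the rest of (1) and (2) we use Cauchy's formula. The infimum defining $V^\dagger(x)$ may be taken over $r\ge1$ when $x\ge\delta$. The one defining $U^\dagger(x)$ may be taken over $r\ge r_1$ when $x\ge x_1$. By \eqref{eq:approx} and the choice of $r_1$,
\begin{equation}\label{eq:circles}
 |L(z)|\lesssim e^{nV(|z|)}\quad(|z|\ge1),\qquad
 |a(y)|\lesssim e^{n(U(|y|)-\eps b)}\quad(|y|\ge r_1),
\end{equation}
with one exception: for the polynomial in the variable $u$, we must first subtract $e^{nF_u}$ on $\Pi$. So only the integrals $K_k(r)$ remain to be estimated. Let $b_u=0$ in the code case and $b_u=\eps b$ in the array case, and write $x=k/n$.

If $x\in J$, take $r=1$. Then
\[
 |(1-w_k)K_k(1)|\le e^{n(P(1)+\eps-c)}\le e^{n(P^\dagger(x)-b_u)}.
\]
If $x$ lies below $J$, we may take $r_1\le r\le1$, with $r=1$ when $x\ge\delta_{R_u}$. If $x$ lies above $J$, we may take $r\ge1$, and only $r\le e^\sigma$ gives an exceptional term. In these two cases we claim that
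\begin{equation}\label{eq:detour}
 |K_k(r)|\lesssim e^{n(P(r)-x\ln r-b_u)}.
\end{equation}
This suffices, since $r=1$ is an optimal radius whenever $w_k\ne0$.

Keep the endpoints of each arc fixed, and move the contour radially to the inner side of $\Pi$ if $x$ is below $J$, or to the outer side if $x$ is above $J$. By Lemma~\ref{lem:perturbed}(3), $\Re F_u-x\ln|u|$ decreases along the radial segments. At their starting points $\Re F_u\le P(r)-b_u$, by Lemma~\ref{lem:perturbed}(1) if $r\ge1$ and by $h\le b$ if $r<1$. It remains to treat the far side. When $x$ is below $J$, we have there
\[
 \Re F_u-x\ln|u|\le P(1)+\eps-\xi\sigma,\qquad\text{while}\quad
 P(r)-x\ln r\ge P(1)-\xi\sigma/2.
\]
When $x$ is above $J$, put $s=\min\{0,\theta-x\}$. Then $\max J_0-x\le s-\xi$, and by Lemma~\ref{lem:slope},
\[
 \Re F_u-x\ln|u|\le P(1)+\eps+(s-\xi)\sigma,\qquad\text{while}\quad
 P(r)-x\ln r\ge P(1)+s\sigma.
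\]
Since $\eps+b_u<\xi\sigma/2$, this proves \eqref{eq:detour}.

For (3), Lemma~\ref{lem:perturbed}(2) shows that $(r\partial_r)^2F>0$ on $(0,r_2]$. So $r$ is unique and stays in a compact subset of $(0,r_2)$. On $|y|=r$, the error in \eqref{eq:approx} is $\lesssim e^{n(F(r)-\eps h(r))}$, and $\Re F$ has its only maximum, a nondegenerate one, at $y=r$. The saddle point method gives, uniformly,
\[
 a_j=(1+o(1))\bigl(2\pi n(r\partial_r)^2F(r)\bigr)^{-1/2}e^{nF(r)}r^{-j}.
\]
For (4), use Cauchy's estimate on a circle $|y|=r$ so small that $|a|\lesssim e^{\gamma n/2}$ on it, and take $x_0|\ln r|\le\gamma/2$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:none}]
On $0<z<1$ we have $F_z=(1-\eps t)V+\eps t\ell+\eps h$. This vanishes at $z=1$, and its left derivative there is $\delta+\eps(t(\theta-\delta)-h_1)$, which is less than $\delta$ by \eqref{eq:hopf}. So we can fix $\rho<1$ close to $1$, and then $\gamma>0$, such that
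\begin{equation}\label{eq:gain}
 F_z(\rho)>\delta\ln\rho+\gamma,\qquad |\ln\rho|<\min\{c/2,\eps b\}.
\end{equation}
Let $y_0$ be the $y$-coordinate of $z=\rho$. We may assume that $y_0<r_2$ and $y_0F'(y_0)<x_1$. Choose $x_0<y_0F'(y_0)$ as in Lemma~\ref{lem:coefficients}(4).

Put $\tilde\alpha_k=\rho^k\alpha_k$ and $\tilde\beta_j=\sum_k\tilde\alpha_k\nu_kp_j(k)$. By \eqref{eq:dilation}, $\tilde\beta_j$ is the pairing of $\beta$ with the coefficients of $A^{n-j}B^j$. So $(\tilde\alpha,\tilde\beta)$ is a Delsarte pair. It satisfies
\begin{equation}\label{eq:damped}
 \tilde\beta_j\gtrsim e^{n\ell(\rho)}y_0^j,\qquad
 \tilde\beta_j\lesssim\rho^{\delta n},\qquad
 \tilde\beta_j\lesssim e^{-nU^\dagger(j/n)}.
\end{equation}
The first bound comes from the constant coefficient of $A^{n-j}B^j$. The second follows from $\tilde\beta_j\le\tilde\beta_0\le q^{-n}\alpha_0+\rho^{\delta n}\beta_0$. The third follows from Proposition~\ref{prop:flat} and \eqref{eq:transfer}.

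We claim that
\begin{equation}\label{eq:osc}
 \Bigl|\sum_k\tilde\alpha_kL_k^{\osc}\Bigr|+\Bigl|\sum_j\tilde\beta_ja_j^{\osc}\Bigr|
 \le e^{n(\eps-c)}\le\rho^{\delta n}.
\end{equation}
In the code case $\mu$ is $R$-flat, and we apply Proposition~\ref{prop:cancel} under the integral defining $K_k(1)$, with $\lambda=\ln\rho-\ii\eta$. In the array case $e^{nR}\tilde\beta=\alpha^{\tilde\mu}$, where $\tilde\mu$ is obtained from $\mu$ by resampling each coordinate with probability $1-\sqrt\rho$. This sequence is $R^*$-flat by \eqref{eq:damped}, and we apply the same proposition with $\lambda=-\ii\eta$. In both cases Lemma~\ref{lem:perturbed}(3) gives \eqref{eq:osc}.

Now evaluate the two sides of \eqref{eq:pair} for $(\tilde\alpha,\tilde\beta)$. Proposition~\ref{prop:flat}, Lemma~\ref{lem:coefficients}(1), and \eqref{eq:osc} give
\[
 \Bigl|\sum_k\tilde\alpha_kL_k\Bigr|\lesssim e^{-\eps bn}+\rho^{\delta n}\lesssim\rho^{\delta n}.
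\]
Parts (2) and (4) of that lemma, with \eqref{eq:damped} and \eqref{eq:osc}, give
\[
 \Bigl|\sum_{j>x_1n}\tilde\beta_ja_j\Bigr|\lesssim\rho^{\delta n},\qquad
 \Bigl|\sum_{j<x_0n}\tilde\beta_ja_j\Bigr|\lesssim\rho^{\delta n}e^{\gamma n}.
\]
The remaining terms are positive by part (3). The one with $j=\lfloor ny_0F'(y_0)\rfloor$ satisfies
\[
 \tilde\beta_ja_j\gtrsim e^{n(\ell(\rho)+F(y_0))}=e^{nF_z(\rho)}.
\]
Hence $F_z(\rho)\le\delta\ln\rho+\gamma$, contradicting \eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:slope} there is an $R$ with $\delta_R=\delta$. Proposition~\ref{prop:mass}, applied at every smaller rate, gives
\[
 \liminf_{n\to\infty}\frac1n\ln D_q(n,d)\ge R.
\]
If $\limsup n^{-1}\ln A_q(n,d)\ge R$, then suitable subcodes form a sequence as in Example~\ref{ex:code}. By Theorem~\ref{thm:none}, this upper limit is therefore less than $R$.

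Similarly, suppose that there are $(d-1)$-wise uniform measures with $\|\mu\|^2\gtrsim e^{-nR^*}$ for infinitely many $n$. Mixing them with the uniform measure preserves $(d-1)$-wise uniformity and lets us arrange that $\|\mu\|^2=e^{-nR^*+o(n)}$. This is a sequence as in Example~\ref{ex:array}, which again does not exist. So there is $\eps>0$ such that, for all large $n$,
\[
 A_q(n,d)\le e^{n(R-2\eps)},\qquad \|\mu\|^{-2}\ge q^ne^{-n(R-2\eps)},\qquad
 D_q(n,d)\ge e^{n(R-\eps)}.
\]
Finally, a random row of an array with $N$ distinct rows has a law with $\|\mu\|^{-2}\le N$.
\end{proof}

\end{document}
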